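# The sharp strong Feller threshold for the three-dimensional stochastic Navier–Stokes equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Romito proved that every Markov solution of the periodic 3D Navier–Stokes equations with non-degenerate additive noise is strong Feller in $H^\alpha$ for $\alpha>1/2$. We prove that this holds if and only if $\alpha\ge1/2$. The transition kernels are continuous from $L^2$ to total variation at every point of $L^3$. For $\alpha<1/2$, no Markov solution is even Feller. Moreover, for every trace-class additive noise, uniqueness in law of energy solutions fails for a dense set of initial data, with no additional force.

## 1. Results

Let $H$ be the space of mean-zero divergence-free fields in $L^2(\mathbb T^3)$, and let $V_\alpha$ be the corresponding subspace of $H^\alpha$. We write $\|\cdot\|_r$ for the $H^r$ norm and $\mathbb P$ for the Leray projection. Put
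$$f\odot g=\tfrac12(f\otimes g+g\otimes f),\qquad \mathcal D=\mathbb P\operatorname{div},\qquad B(f,g)=\mathcal D(f\odot g).$$
We study
$$du+(-\nu\Delta u+B(u,u))\,dt=Q^{1/2}d\mathcal W,$$
where $Q$ is a positive trace-class operator on $H$ and $\mathcal W$ is a cylindrical Wiener process.

We use the solution concept of [15, 16]. A solution of the martingale problem is a law on $C([0,\infty);V_{-2})$. It determines its noise, and hence the solution $z$ of $dz=\nu\Delta z\,dt+Q^{1/2}d\mathcal W$, $z(0)=0$. The field $v=u-z$ solves
$$\partial_tv-\nu\Delta v+B(v+z,v+z)=0.\tag{1}$$
The law is an *energy martingale solution* if $v\in L^\infty_{\rm loc}H\cap L^2_{\rm loc}V_1$ almost surely and, for $s=0$ and almost every $s>0$, and all $t\ge s$,
$$\tfrac12\|v(t)\|_0^2+\nu\int_s^t\|\nabla v\|_0^2\le\tfrac12\|v(s)\|_0^2+\int_s^t\langle u\cdot\nabla v,z\rangle\quad\text{a.s.}$$
Let $\mathcal C(y)$ be the set of such laws with $u(0)=y$.

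A *Markov solution* is a measurable family $P_y\in\mathcal C(y)$, $y\in H$, that satisfies the Markov property, for each $y$, outside a null set of exceptional times. Write $p_t(y,\cdot)$ for its kernels and $\mathcal P_t\varphi(y)=E_y\varphi(u(t))$. It is *$X$-strong Feller* if $\mathcal P_t\varphi$ is continuous on $X$ for every $t>0$ and every bounded Borel $\varphi$ on $H$. The non-degeneracy assumption of [15] is:

**(ND)** For some $\alpha_0>0$, the operator $(-\Delta)^{3/4+\alpha_0}Q^{1/2}$ is bounded on $H$ with bounded inverse.

### Previous results

Strong Feller Markov solutions were constructed by Da Prato–Debussche [6] and Flandoli–Romito [7]. We use two results of Romito.

**(R1)** [16, Theorem 2.3 and the proof of Lemma 3.3] Markov solutions exist. If $y_n\to y$ in $H$ and $P_n\in\mathcal C(y_n)$, then a subsequence of $(P_n)$ converges weakly to an element of $\mathcal C(y)$.

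**(R2)** [15, Theorem 4.1] Under (ND), every Markov solution is $V_\alpha$-strong Feller for every $\alpha>1/2$.

To my knowledge, (R2) is the best known range. The paper [15] leaves $\alpha=1/2$ open and gives no counterexample below it. The extensions [1, 17] to mildly degenerate noise use subcritical topologies.

Non-uniqueness in law is known outside the energy class [9]. In the energy class it is known when a specially constructed force is added to the noise [3, 10], following [2]. For the deterministic unforced equation on $\mathbb R^3$, non-uniqueness of Leray–Hopf solutions was recently proved with computer assistance [12, 4] and analytically [11].

### New results

**Theorem 1.** Assume (ND), and let $\alpha\ge0$ and $p\ge2$. A Markov solution is $V_\alpha$-strong Feller if and only if $\alpha\ge1/2$. It is $(H\cap L^p)$-strong Feller if and only if $p\ge3$. More precisely:

(a) If $y\in H\cap L^3$ and $y_n\to y$ merely in $H$, then $\|p_t(y_n,\cdot)-p_t(y,\cdot)\|_{TV}\to0$ for every $t>0$.

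(b) For every sufficiently small $t>0$ there is a bounded smooth function $\varphi$ of finitely many Fourier coefficients with the following property. For every Markov solution, $\mathcal P_t\varphi$ is discontinuous on each $V_\alpha$ with $\alpha<1/2$, and on each $H\cap L^p$ with $p<3$. This part does not need (ND).

**Theorem 2.** There is a set of data $y_*\in H\cap B^{1/2}_{2,\infty}$, dense in every $V_\alpha$ with $0\le\alpha<1/2$, with the following property. For every trace-class $Q$, the set $\mathcal C(y_*)$ contains two laws that are mutually singular on every time interval $[0,\delta]$, $\delta>0$.

We do not decide whether (b) persists for large $t$, or whether uniqueness in law holds for smooth data. Both negative results follow from the next theorem.

**Theorem 3.** There are constants $\rho\ge2$ and $C$, depending only on $\nu$, with the following property. Let $y_0\in H$ be a trigonometric polynomial. Let $t_1>0$ be sufficiently small, depending on $y_0$ and $\nu$, and put $t_k=\rho^{2-2k}t_1$. Then there are trigonometric polynomials $y_n\in H$ and affine functionals $\ell_k$ of finitely many Fourier coefficients, all independent of $Q$, such that:

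(i) $y_n-y_{n-1}$ has degree at most $Ct_n^{-1/2}$ and $L^2$ norm at most $Ct_n^{1/4}$;

(ii) for $n>k\ge1$ and every $P\in\mathcal C(y_n)$,
$$P\Big[\,\big|\ell_k(u(t_k))-\mathbf 1_{\{n-k\text{ even}\}}\big|>\tfrac14\Big]\le C\sqrt{t_k}\,\operatorname{tr}Q.$$

*Proof of Theorems 1(b) and 2.* By (i), $y_n$ converges to some $y_*\in B^{1/2}_{2,\infty}$ in every $V_\alpha$ with $0\le\alpha<1/2$, hence in every $L^p$ with $p<3$. Also $\|y_*-y_0\|_\alpha\le C_\alpha t_1^{1/4-\alpha/2}$, which gives density.

Take $t=t_1$ and $\varphi=f\circ\ell_1$, where $f:\mathbb R\to[0,1]$ is smooth, equals $0$ on $(-\infty,1/4]$, and equals $1$ on $[3/4,\infty)$. If $C\sqrt t\operatorname{tr}Q<1/2$, then (ii) shows that $\mathcal P_t\varphi(y_n)$ does not converge.

By (R1), even and odd $n$ give two limit laws in $\mathcal C(y_*)$. The events in (ii) are open, so the bounds pass to the limits. By Borel–Cantelli, under either limit law, $\ell_k(u(t_k))$ almost surely follows the corresponding parity pattern for all large $k$. The two patterns are incompatible. ∎

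**The construction.** The datum contains one localized unstable shear wave at each scale. A wave amplifies a small perturbation, whose quadratic stress then acts as a point impulse at the next larger scale. This is the transfer mechanism of Hou–Qin–Song–Zhang [11], who use swirls and also evaluate the transfer by an adjoint equation. Their normalized amplitude law is $a\mapsto a^2$, and they select an orbit by shooting.

We place the negative of the expected impulse in the initial datum. The law becomes $a\mapsto1-a^2$. Its 2-cycle $\{0,1\}$ is superattracting, and therefore survives noise. Alternation by parity of scales goes back to Palasek [14] and Coiculescu–Palasek [5]. No result of these papers is used below.

Replacing $u$ by $\nu^{-1}u(t/\nu)$, we assume from now on that $\nu=1$.

## 2. Proof of Theorem 1(a)

Direct computation gives
$$E\|z(t)\|_0^2\le t\operatorname{tr}Q,\qquad E\|\nabla z(t)\|_0^2\le\tfrac12\operatorname{tr}Q.\tag{2}$$
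The process $z$ is continuous in $H$. Since it is Gaussian, it also lies in $L^{10}_{\rm loc}V_1$ almost surely. The next lemma is the usual Prodi–Serrin argument.

**Lemma 4.** Under any $P\in\mathcal C(y)$, the following holds almost surely. If $\bar v$ solves (1) on $[0,\delta]$ with datum $\bar y\in H$, and $\bar u=\bar v+z\in L^4(0,\delta;L^6)$, then
$$\sup_{[0,\delta]}\|u-\bar u\|_0^2+\int_0^\delta\|u-\bar u\|_1^2\le C\|y-\bar y\|_0^2\exp\Big(C\int_0^\delta\|\bar u\|_{L^6}^4\Big).$$

*Proof.* Since $\bar u\otimes\bar u\in L^2L^2$, we have $\bar v\in C_tH\cap L^2V_1$, with energy equality. Also $u\in L^4L^3$, so $u\cdot\nabla u\in L^{4/3}L^{6/5}$, which pairs with $\bar v\in L^4L^6$. After spatial mollification, each equation can therefore be tested with the other solution.

By weak continuity, the energy inequality for $v$ from time $0$ holds for all $t$ simultaneously. Combining these relations gives, for $d=u-\bar u$,
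$$\tfrac12\|d(t)\|_0^2+\int_0^t\|\nabla d\|_0^2\le\tfrac12\|d(0)\|_0^2+\int_0^t\langle d\cdot\nabla d,\bar u\rangle.$$
The last integrand is at most $\frac12\|\nabla d\|_0^2+C\|\bar u\|_{L^6}^4\|d\|_0^2$. Apply Gronwall's lemma. ∎

Let $y$ and $y_n$ be as in (a). By passing to subsequences we may assume $\sum\|y_n-y\|_0^2<\infty$.

Marcinkiewicz interpolation gives $e^{t\Delta}y\in L^4(0,1;L^6)$, as in [8]. Moreover $\|e^{t\Delta}\mathcal DR\|_{L^6}\le Ct^{-3/4}\|R\|_{L^3}$, so the Duhamel bilinear form is bounded on $L^4L^6$ by the Hardy–Littlewood–Sobolev inequality. Hence, for a small absolute constant $c$, Picard iteration on the event
$$\Omega_\delta=\{\|e^{t\Delta}y+z\|_{L^4(0,\delta;L^6)}\le c\}$$
gives a solution $\bar u$ with datum $y$ and norm at most $2c$. It is a measurable function of $z$. The probability of $\Omega_\delta$ does not depend on $n$ and tends to $1$ as $\delta\to0$.

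By Lemma 4, $E_{y_n}[\mathbf 1_{\Omega_\delta}\|u(s)-\bar u(s)\|_1^2]\to0$ for almost every $s<\delta$. The law of $z$ does not depend on $n$. So, for almost every such $s$, the measures $P_{y_n}[u(s)\in\cdot\,,\Omega_\delta]$ converge weakly on $V_1$ to $P_y[u(s)\in\cdot\,,\Omega_\delta]$. Choose such an $s<t$ that is non-exceptional for $y$ and all $y_n$. By (R2) with $\alpha=1$,
$$\limsup_n|\mathcal P_t\varphi(y_n)-\mathcal P_t\varphi(y)|\le2\|\varphi\|_\infty P_y[\Omega_\delta^c].$$
Thus $p_t(y_n,\cdot)\to p_t(y,\cdot)$ setwise, for every $t>0$.

For total variation, take Borel functions $|\varphi_n|\le1$ and a non-exceptional $s\in(0,t)$ with $p_s(y,V_1)=1$. By (R2), all the measures $p_{t-s}(y',\cdot)$, $y'\in V_1$, are absolutely continuous with respect to one probability measure $\mu$, namely a mixture over a countable dense set.

Along a subsequence, $\varphi_n\to\varphi$ weak-* in $L^\infty(\mu)$. Then $g_n=\mathcal P_{t-s}(\varphi_n-\varphi)\to0$ pointwise on $V_1$. Egorov's theorem and setwise convergence at time $s$ give $\mathcal P_sg_n(y_n)\to0$ and $\mathcal P_sg_n(y)\to0$. Hence $\mathcal P_t\varphi_n(y_n)-\mathcal P_t\varphi_n(y)\to0$. Since this applies to every subsequence, (a) follows. ∎

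The rest of the paper proves Theorem 3.

## 3. A decaying Kolmogorov flow

### Conventions

Let $\sigma$ be large, let $T\in[\sigma^2,2\sigma^2]$, and let $N\ge\sigma$ be an integer. We work on $\mathbb T_N=(\mathbb R/2\pi N\mathbb Z)^3$, for times in $[0,T]$. Constants are independent of $\sigma,T,N$.

We write $p\lesssim q$ if, for every $\epsilon>0$, we have $p\le e^{\epsilon\sigma}q$ for all sufficiently large $\sigma$, uniformly in the other parameters. In particular $C\sigma^C\lesssim1$.

Put $\hat f(\xi)=\int fe^{-i\xi\cdot x}dx$ and $\|f\|_{\mathcal A}=|\mathbb T_N|^{-1}\sum_\xi|\hat f(\xi)|$. The *spectrum* of a field $f$ is the support of $\hat f$. For a vector $b$, put $b_h=(b_1,0,b_3)$. We use
$$\|fg\|_r\le C\|f\|_{\mathcal A}\|g\|_r,\qquad\|f\|_{\mathcal A}\le C\|f\|_2,\qquad\|B(f,g)\|_{-1/2}\le C\|f\|_1\|g\|_1.\tag{3}$$
In the first inequality, either $r=0$ or $f$ has spectrum in a fixed ball. The symbol of $\mathcal D$ is Lipschitz. So, for lattice frequencies $|\eta|\le1$,
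$$\|[e^{i\eta\cdot x},\mathcal D]f\|_0+\|[e^{i\eta\cdot x},\Delta]f\|_{-1}\le C|\eta|\|f\|_0.\tag{4}$$

Let $S_A(t,s)$ be the propagator of $\partial_tw-\Delta w+2B(A,w)=0$, acting on all vector fields. If $A$ has spectrum in a fixed ball and $\|A\|_{\mathcal A}\le C\sigma$, Duhamel's formula gives, for fixed $r\le r'$,
$$\|S_A(t,s)\|_{H^r\to H^{r'}}\le C(t-s)^{(r-r')/2}\qquad(0<t-s\le2\sigma^{-2}).\tag{5}$$
For a phase $\phi$, set
$$U=\sigma e^{-t}\sin(x_2+\phi)\,e_1,\qquad\tau(t)=\sigma(1-e^{-t}).$$

**Proposition 5.** There are absolute constants $\lambda>0$ and $\gamma\in(0,1)$ such that, with $G=e^{\lambda\sigma}$, the following hold for divergence-free fields and large $\sigma$.

(a) For every $\epsilon>0$ there are $C_\epsilon$ and $\kappa_\epsilon\in(0,1/2)$ with the following property. If $w$ has a single horizontal frequency $\xi_h$, with $\kappa=|\xi_h|$, and $0\le\beta\le1$, then
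$$\|S_{\beta U}(t,s)w\|_0\le C_\epsilon\sigma^3e^{(\mu+\epsilon)(\tau(t)-\tau(s))}\|w\|_0.$$
Here $\mu=\lambda|\xi_1|/\kappa$ if $\kappa_\epsilon\le\kappa\le1/\kappa_\epsilon$, and $\mu=0$ otherwise.

(b) Every solution $w(t)=S_U(t,0)w(0)$ satisfies
$$\|w_3\|_{L^2L^2}\le\tfrac12\|w_2\|_{L^2L^2}+CG^{1-\gamma}\|w(0)\|_2.$$

(c) For every $\epsilon>0$ there are an open ball $\mathcal B\subset\mathbb R^3$ and $c>0$ such that, for $w(0)$ independent of $\phi$,
$$\frac1{2\pi}\int_0^{2\pi}\|w_2\|_{L^2L^2}^2\,d\phi\ge c\,e^{-\epsilon\sigma}G^2\,|\mathbb T_N|^{-1}\sum_{\xi\in\mathcal B}|\hat w_2(0,\xi)|^2.$$

*Proof.* **Step 1: reduction.** The pressure satisfies $\Delta p=-2\beta\,\partial_2U_1\,\partial_1w_2$. At a fixed horizontal frequency, energy estimates therefore give
$$\frac d{dt}\|w\|_0\le-\kappa^2\|w\|_0+\sigma e^{-t}\|w_2\|_0,\tag{6}$$
$$\frac d{dt}\|w_3\|_0\le-\kappa^2\|w_3\|_0+\frac{2|\xi_1\xi_3|}{\kappa^2}\sigma e^{-t}\|w_2\|_0\qquad(\kappa>0).\tag{7}$$
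If $\beta\xi_1=0$, then $w_2$ solves the heat equation. Otherwise we use the Orr–Sommerfeld equation
$$(\partial_t-\Delta)\Delta w_2+\beta U_1\partial_1(\Delta+1)w_2=0.$$

The evolution preserves each *fibre* $\{(\xi_1,\eta+n,\xi_3):n\in\mathbb Z\}$, where $|\eta|\le1/2$. Let $f_n$ be the coefficients of $w_2$ on a fibre, normalized so that $\|f\|_{\ell^2}=\|w_2\|_0$. Put
$$D_n=\kappa^2+(\eta+n)^2,\quad\omega=Df,\quad\sigma'=\beta\sigma|\xi_1|/\kappa,\quad\vartheta=\sigma'(1-e^{-t}).$$
After a translation in $x_2$, the equation becomes
$$\partial_\vartheta\omega=L\omega-\frac{D\omega}{\sigma'-\vartheta},\qquad L=J-JD^{-1},\qquad(J\omega)_n=\frac\kappa2(\omega_{n+1}-\omega_{n-1}).\tag{8}$$

The bounded operator $L$ depends only on $\pi=(\kappa,\eta)$, and continuously so. The operator $J$ is skew-adjoint, and $JD^{-1}$ is compact with norm at most $1/\kappa$. Hence solutions of (8) grow at rate at most $1/\kappa$. Also, the spectrum of $L$ in the open right half-plane consists of isolated eigenvalues of finite multiplicity. Define
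$$\lambda=\sup_\pi\,\max\operatorname{Re}\operatorname{spec}L_\pi.$$

**Step 2: small $\kappa$, and $0<\lambda<\infty$.** Let $\kappa\le\kappa_0\le1/2$ and $d_n=1-1/D_n$. Then $|d_0|\le1/D_0$, $|d_{\pm1}|\le12D_0^{1/2}$, and $|d_n|\le3$ for $n\ne0$.

Replace the coordinate $\omega_0$ by $\kappa_0^{1/2}\omega_0/D_0$. This leaves $D$ unchanged, and bounds every entry of the tridiagonal matrix $L$ by $C\kappa_0^{1/2}$. The new norm is equivalent to $\|w_2\|_2$, with constants depending only on $\kappa_0$. So the growth rate is at most $C\kappa_0^{1/2}$. In particular $\lambda<\infty$.

For positivity we use the continued fraction method of Meshalkin–Sinai [13]. Take $\pi=(1/2,0)$, so that $d_0=-3$ and $0<d_n<1$ for $n\ne0$. For $\mu>0$ put $c_n=4\mu/d_n$ and
$$r_n=1/(c_n+1/(c_{n+1}+\cdots))\qquad(n\ge1).$$
These fractions converge, are continuous in $\mu$, and satisfy $r_nr_{n+1}\le(1+16\mu^2)^{-1}$.

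Set $q_0=1$, $q_n=-r_nq_{n-1}$ and $q_{-n}=(-1)^nq_n$. Then $q\in\ell^2$, and $q_{n+1}-q_{n-1}=c_nq_n$ for $n\ne0$. The same relation holds for $n=0$ when $r_1=2\mu/3$. This equation has a root $\mu>0$, because $c_2/(1+c_1c_2)\le r_1\le1/c_1$. Then $(q_n/d_n)$ is an eigenvector of $L$ with eigenvalue $\mu$.

**Step 3: comparison with the inviscid flow.** Fix $\pi_0$ and $l>0$. We claim that there are $\nu_0>0$ and a neighbourhood of $\pi_0$ in which the following holds. The propagator $Z$ of (8) over any interval of length $l$ in $[0,\sigma'-1/\nu_0]$ satisfies
$$\|Z-e^{lL_{\pi_0}}\|\le4.\tag{9}$$

Let $Z^0$ be the contractive propagator obtained by replacing $L$ with $J$. The operators $DJD^{-1}$ and $D^{-1}JD$ are bounded. So, on a subinterval of length $l'$, the two Duhamel formulas give
$$\|(Z^0-e^{l'J})D^{-1}\|+\|D^{-1}(Z^0-e^{l'J})\|\le C_l\nu_0.$$
Expand $Z$ and $e^{lL_\pi}$ in Dyson series in $-JD^{-1}$. The zeroth terms differ by at most $2$. In every other term, each propagator is adjacent to a factor $JD^{-1}=D^{-1}(DJD^{-1})$. These terms therefore differ by at most $C_l\nu_0$ in total. Continuity in $\pi$ gives (9).

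Now choose $l$ with $\|e^{lL_{\pi_0}}\|+4\le e^{(\lambda+\epsilon)l}$. Every $\vartheta$-interval consists of blocks as in (9) and a remainder of length at most $l+1/\nu_0$. So (8) grows at rate at most $\lambda+\epsilon$, with a constant that is uniform on compact sets of $\pi$. Together with Steps 1 and 2, this gives
$$\|w_2(t)\|_2\le C_\epsilon e^{(\mu+\epsilon)(\tau(t)-\tau(s))}\|w_2(s)\|_2,$$
with $\mu$ as in (a). Now (6) and (5) prove (a).

**Step 4: invariant cones.** Fix $\pi_0$ and $b>0$. Fix also $\mu>0$ that is not the real part of an eigenvalue of $L_{\pi_0}$. Let $\Pi$ be the spectral projection of $L_{\pi_0}$ onto $\{\operatorname{Re}>\mu\}$, and put
$$\mathcal K=\{\omega:\|\Pi\omega\|\ge b\|(1-\Pi)\omega\|\}.$$
There are $\mu_-<\mu<\mu_+$ such that, for large $l$, the operator $e^{lL_{\pi_0}}$ expands $\operatorname{ran}\Pi$ by at least $e^{\mu_+l}$ and has norm at most $e^{\mu_-l}$ on $\ker\Pi$. The error in (9) does not depend on $l$. So, for a large fixed $l$:

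- if $\omega\in\mathcal K$, then $Z\omega\in\mathcal K$ and $\|\Pi Z\omega\|\ge e^{\mu l}\|\Pi\omega\|$;
- if $\omega\notin\mathcal K$, then $\|(1-\Pi)Z\omega\|\le e^{\mu l}\|(1-\Pi)\omega\|$.

Let $\beta=1$ and $|\xi_1|\ge\kappa/2$. Let $\bar\vartheta$ be the last multiple of $l$ in $[0,\sigma'-1/\nu_0]$, and let $\bar t$ be the corresponding time. On $[\bar t-1,\bar t]\subset[0,T]$ the amplitude $\sigma'e^{-t}$ is bounded independently of $\sigma$. Parabolic smoothing gives
$$\|\omega(\bar\vartheta)\|\le C\|w_2\|_{L^2L^2}.\tag{10}$$

For (b), take $b=1$ and $\mu<\lambda/2$. Before entering $\mathcal K$, the orbit grows at rate at most $\mu$. After entering, its norms at block endpoints are dominated by a geometric progression ending at $C\|\omega(\bar\vartheta)\|$. The interval after $\bar\vartheta$ has bounded length. Hence
$$\int_0^{\sigma'}\|\omega\|\,d\vartheta\le CG^{1/2}\|\omega(0)\|+C\|w_2\|_{L^2L^2}.$$
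By compactness, this is uniform for $\kappa\in I=[\kappa_{\lambda/2},1/\kappa_{\lambda/2}]$. Then (7) and Young's convolution inequality give
$$\|w_3\|_{L^2L^2}\le CG^{1/2}\|w(0)\|_2+C_*\frac{|\xi_3|}\kappa\|w_2\|_{L^2L^2}.$$
Fix $\theta\in(0,1/2]$ with $C_*\theta\le1/2$. This proves (b) on fibres with $\kappa\in I$ and $|\xi_3|\le\theta\kappa$. On all other fibres, (a) gives $\|w\|_{L^2L^2}\le CG^{1-\gamma}\|w(0)\|_0$ for a fixed $\gamma\in(0,1/2)$. Sum over fibres.

For (c), choose $\pi_0$ and $\mu$ with $\mu$ close to $\lambda$ and $\Pi\ne0$. Some coordinate vector is not annihilated by $\Pi$, and it belongs to $\mathcal K$ if $b$ is small. By cone invariance and (10), the solution starting from this single mode has $\|w_2\|_{L^2L^2}\ge ce^{\mu\sigma'}\|w_2(0)\|_0$, for all $\pi$ near $\pi_0$. Requiring also that $|\xi_1|/\kappa$ be close to $1$ leaves an open set of initial frequencies. Choose $\mathcal B$ inside it.

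Finally, changing $\phi$ conjugates the fibre evolution by $\operatorname{diag}(e^{in\phi})$. Averaging over $\phi$ therefore removes the cross terms between distinct initial modes, which proves (c). ∎

## 4. A localized wave

Set
$$K=\lceil G^{\gamma/1000}\rceil,\qquad\Lambda=K^{10},\qquad\rho=K^{20},\qquad m=\rho^3G^{-2},\qquad G_t=e^{\lambda\tau(t)}.$$
Then $\rho^{20}\le G$ for large $\sigma$. Any fixed positive power of $K$ dominates the losses hidden in $\lesssim$. From now on $N\ge\rho$.

Let $\chi$ be a product of Fejér kernels, normalized so that $\chi(0)=1$, with
$$0\le\chi\le1,\qquad\|\chi\|_{\mathcal A}=1,\qquad\|\chi\|_0\le C\Lambda^{3/2},\qquad\operatorname{supp}\hat\chi\subset\{|\xi|\le1/\Lambda\}.$$

Call $f$ *thin* if its spectrum lies within distance $C/\Lambda$ of $\{ne_2:n\in\mathbb Z,\ |n|\le C\}$. Write $f=f^{sl}+f^{os}$, where the slow part $f^{sl}$ corresponds to $n=0$. For thin $f$, in both $\mathcal A$ and $L^2$,
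$$\|\nabla_hf\|+\|\nabla f^{sl}\|+\|\mathbb Pf^{os}-(f^{os})_h\|\le C\Lambda^{-1}\|f\|.\tag{11}$$

Put $\operatorname{Res}A=\partial_tA-\Delta A+B(A,A)$. A *background* is a smooth, real, mean-zero, divergence-free field $Y$ on $[0,T]\times\mathbb T_N$ such that, at all times,
$$\operatorname{supp}\hat Y\subset\{|\xi|\le1/\Lambda\},\qquad\|Y\|_{\mathcal A}\le1/\Lambda,\qquad\|\operatorname{Res}Y\|_0\le m/\Lambda.$$

**Lemma 6.** For each background $Y$ and phase $\phi$ there is a thin, real, mean-zero, divergence-free field $W$ such that, with $A=Y+W$,
$$\|W\|_0\le\Lambda^2,\quad\|W(T)\|_1\le G^{-3},\quad\|A-\chi U\|_{\mathcal A}\le C\sigma^2\Lambda^{-1/2},\quad\|\operatorname{Res}A\|_0\le2m/\Lambda.$$

*Proof.* For thin fields put $\|f\|_*=\|f\|_{\mathcal A}+\Lambda^{-3/2}\|f\|_0$ and
$$[f]=\sup_te^{t/2}\big(\|f^{os}\|_*+\Lambda^{1/2}\|f^{sl}\|_*\big).$$
The operator
$$\mathcal If(t)=\int_0^te^{(t-s)\Delta}f^{os}\,ds-\int_t^Te^{(t-s)\Delta}f^{sl}\,ds$$
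is a right inverse of $\partial_t-\Delta$. It satisfies $[\mathcal If]\le C[f]$, because $|\xi|^2\ge3/4$ on oscillatory frequencies and $|\xi|^2\le1/4$ on slow ones.

For thin divergence-free $f$ and $g$,
$$[B(f,g)]\le C\Lambda^{-1/2}[f][g],\qquad[B(Y,g)]\le C\Lambda^{-1/2}[g].$$
Indeed, on the slow part of $B(f,g)$, the divergence gains a factor $\Lambda^{-1}$. For the oscillatory part, write $f\cdot\nabla g=f_2\partial_2g+f_h\cdot\nabla_hg$ and use (11), which gives $\|f_2\|_*\le\|f^{sl}\|_*+C\Lambda^{-1}\|f\|_*$. The second bound follows from $\|Y\|_{\mathcal A}\le1/\Lambda$.

Let $\mathcal N(W)=B(W,W)+2B(Y,W)$, and define
$$W^0=e^{t\Delta}\mathbb P(\chi U(0)),\qquad W^{j+1}=W^0-\mathcal I\mathcal N(W^j).$$
Then $[W^0]\le C\sigma$ and $\|W^0-\chi U\|_{\mathcal A}\le C\sigma/\Lambda$. For each fixed $j$, induction shows that $W^j$ is thin and that
$$[W^{j+1}-W^j]\le C_j\sigma(\sigma\Lambda^{-1/2})^{j+1}.$$
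Moreover
$$\operatorname{Res}(Y+W^{j+1})-\operatorname{Res}Y=\mathcal N(W^{j+1})-\mathcal N(W^j).$$
For a large $j$ depending only on $\gamma$, this has $L^2$ norm at most $G^{-3}\le m/\Lambda$. Take $W=W^{j+1}$. The bound on $W(T)$ follows from $T\ge\sigma^2$. ∎

The next lemma shows that localization preserves the sharp growth rate, and that the amplification has died out by time $T$.

**Lemma 7.** Let $A=U$, or let $A$ be as in Lemma 6. For fixed $r\le r'$ and $0\le s<t\le T$,
$$\|S_A(t,s)\|_{H^r\to H^{r'}}\lesssim(t-s)^{(r-r')/2}\,G_t/G_s,\tag{12}$$
$$\|S_A(T,s)\|_{H^r\to H^{r'}}\lesssim(T-s)^{(r-r')/2}.\tag{13}$$

*Proof.* Fix $\epsilon\in(0,1)$ and $s$. Define
$$\Phi(t,\xi)=\big(2\epsilon+\lambda\min\{1,|\xi_h|/\kappa_\epsilon\}\big)\tau(t)-\epsilon t\min\{1,|\xi_h|^2\},$$
and let $E_t$ be the Fourier multiplier with symbol $e^{\Phi(s,\xi)-\Phi(t,\xi)}$.

At a fixed horizontal frequency, (6) bounds $S_{\beta U}(t,t')$ on divergence-free fields by $e^{\tau(t)-\tau(t')-\kappa^2(t-t')}$. Take the geometric mean of this bound and Proposition 5(a), with weights $\epsilon$ and $1-\epsilon$. Using also (5), we obtain
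$$\|E_tS_{\beta U}(t,t')E_{t'}^{-1}\|_{H^{-j}\to L^2}\le C_\epsilon\sigma^C(t-t')^{-j/2},\qquad j=0,1.\tag{14}$$
This extends to all vector fields. Indeed, the gradient part solves the heat equation, which obeys the same bound, and it enters the divergence-free part through Duhamel's formula.

For $A=Y+W$ we freeze the envelope. Choose a real bump function $p$ on the frequency lattice, supported in $|\eta|\le\Lambda^{-1/2}$, with
$$\|p\|_{\ell^2}=1,\qquad\|p(\cdot-\theta)-p\|_{\ell^2}\le C|\theta|\Lambda^{1/2}.$$
Put
$$\mathcal Jw(x,x')=\sum_\eta p(\eta)e^{i\eta\cdot(x-x')}w(x).$$
We measure a function $F(x,x')$ by the root mean square over $x'$ of $\|E_tF(\cdot,x')\|_r$.

The function $\Phi$ is independent of $\xi_2$ and is $C_\epsilon\sigma^2$-Lipschitz in $\xi$. So horizontal frequency shifts of size $C\Lambda^{-1/2}$ change the weight by a bounded factor. By Parseval's identity in $x'$, the norm of $\mathcal Jw$ is therefore comparable to $\|E_tw\|_r$. For the same reason, (4) and the multiplier bound (3) for thin functions hold with the weight.

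If $w(t)=S_A(t,s)w(s)$, then
$$\begin{aligned}\big(\partial_t-\Delta+2B(\chi(x')U,\cdot)\big)\mathcal Jw={}&[\mathcal J,\Delta]w-2[\mathcal J,\mathcal D](A\odot w)-2\mathcal D\mathcal J((A-\chi U)\odot w)\\&-2\mathcal D\big((\chi(x)-\chi(x'))\mathcal J(U\odot w)\big).\end{aligned}$$
Each term on the right has weighted $H^{-1}$ norm at most $C\sigma^2\Lambda^{-1/2}\|E_tw\|_0$. For the first two, use (4). For the third, use Lemma 6. For the last, expand $\chi$ in frequencies $|\theta|\le1/\Lambda$. Multiplication by $e^{i\theta\cdot x}-e^{i\theta\cdot x'}$ replaces $p$ by $p(\cdot-\theta)-p$, up to the factor $e^{i\theta\cdot x'}$.

Apply (14) with $\beta=\chi(x')$, and then Minkowski's inequality:
$$\|E_tw(t)\|_0\le C_\epsilon\sigma^C\Big(\|w(s)\|_0+\Lambda^{-1/2}\int_s^t(t-t')^{-1/2}\|E_{t'}w(t')\|_0\,dt'\Big).$$
For large $\sigma$ the integral can be absorbed. So for both choices of $A$,
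$$\|S_A(t,s)\|_{L^2\to L^2}\le C_\epsilon\sigma^C\sup_\xi e^{\Phi(t,\xi)-\Phi(s,\xi)}.$$

This proves (12) for $r=r'=0$. For $t\ge T-1$, the exponent is at most $2\epsilon\sigma+C_\epsilon$. To see this, note that if $s\ge T/2$, then $\tau(t)-\tau(s)\le1$. Otherwise $t-s\ge\sigma^2/3$, and we use $\lambda q/\kappa_\epsilon-\epsilon q^2/3\le C_\epsilon$ with $q=\sigma\min\{1,|\xi_h|\}$.

For the other Sobolev indices, apply (5) on the first and last subintervals of length $\sigma^{-2}$. This costs only powers of $\sigma$. ∎

Using (5) for short times and (12) otherwise, we also get
$$\|S_A(t,s)f\|_1\lesssim\|f\|_1+G\|f\|_{-6}.\tag{15}$$

Write $\operatorname{def}\psi$ for the symmetric gradient. On divergence-free fields, the adjoint equation is
$$-\partial_t\psi-\Delta\psi=2\mathbb P((\operatorname{def}\psi)A),\qquad\psi(T)=\psi_T.\tag{16}$$

**Lemma 8.** Let $A$ be as in Lemma 6. Let $\psi_T$ be divergence-free, with spectrum in $|\xi|\le1/\Lambda$, $\|\nabla\psi_T\|_{\mathcal A}\le C$ and $\|\nabla\psi_T\|_0\le G$. Put $\Sigma=\operatorname{def}\psi_T$. Then, for all $t\in[0,T]$,
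$$\big\|\nabla\big(\psi-\psi_T-\chi U_1(\Sigma e_1)_h\big)\big\|_{\mathcal A}\lesssim\Lambda^{-1/2}.$$

*Proof.* Define thin fields by $\psi^0=e^{(T-t)\Delta}\psi_T$ and
$$\psi^{j+1}(t)=2\int_t^Te^{(t'-t)\Delta}\mathbb P((\operatorname{def}\psi^j)A)\,dt'.$$
Let $n_j=\sup_t\|\nabla\psi^j\|$, in either $\mathcal A$ or $L^2$. Then $n_1\lesssim n_0$, and (11) gives $\|\nabla(\psi^{j+1})^{sl}\|\lesssim\Lambda^{-1}n_j$.

Let $f$ be thin and oscillatory. Since $\|A_2\|_{\mathcal A}\lesssim\Lambda^{-1/2}$, the field
$$2(\operatorname{def}f)A=A\cdot\nabla f+\sum_iA_i\nabla f_i$$
differs from $(A\cdot\partial_2f)e_2$ by $\lesssim\Lambda^{-1/2}\|\nabla f\|$. For thin scalars $g$ we have $\|\nabla\mathbb P(ge_2)\|\le C\Lambda^{-1}\|g\|$, because $|\xi||\mathbb P(\xi)e_2|=|\xi_h|$. Therefore, for fixed $j\ge1$,
$$n_{j+1}\lesssim\Lambda^{-1/2}n_j+\Lambda^{-1}n_{j-1},\qquad\text{and so}\qquad n_j\lesssim\Lambda^{-(j-1)/2}n_0.$$

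The remainder $\psi-\sum_{i\le j}\psi^i$ solves (16) with zero terminal value and the additional thin source $2\mathbb P((\operatorname{def}\psi^j)A)$. By (12) and duality, its $H^3$ norm is $\lesssim G^2\Lambda^{-(j-1)/2}$. This is at most $G^{-1}$ for a large fixed $j$. By (3), it follows that $\|\nabla(\psi-\psi^0-\psi^1)\|_{\mathcal A}\lesssim\Lambda^{-1/2}$.

We have $\|\nabla(\psi^0-\psi_T)\|_{\mathcal A}\lesssim\Lambda^{-2}$. In the formula for $\psi^1$, replace successively $\operatorname{def}\psi^0$ by $\Sigma$, $A$ by $\chi U$, $\mathbb P$ by the horizontal projection, $e^{(t'-t)\Delta}$ by $e^{-(t'-t)}$, and $T$ by $\infty$. Each replacement costs $\lesssim\Lambda^{-1/2}$. The result is $\chi U_1(\Sigma e_1)_h$, since $2\int_t^\infty e^{-(t'-t)}e^{-t'}dt'=e^{-t}$. ∎

## 5. One step of the cascade

Fix a smooth even function $\zeta$ that equals $1$ on the unit ball and is supported in $|\xi|\le2$. For a real symmetric traceless matrix $M$, define the *impulse* $h=h(M)$ by
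$$\hat h(\xi)=i\,\zeta(\xi/K)\,\mathbb P(\xi)M\xi.$$
It is a frequency truncation of $\mathcal D$ applied to $M$ times the Dirac mass at the origin. For $r\ge0$ and $|\eta|\le1$,
$$\|h\|_r\le CK^{r+5/2}|M|,\qquad\|h\|_{-6}\asymp|M|,\qquad\|(e^{i\eta\cdot x}-1)h\|_0\le C|\eta|K^{3/2}|M|.$$
Let $a(t)=S_U(t,0)h$. By (12) and (15),
$$\|a(t)\|_0\lesssim K^{5/2}G_t|M|,\qquad\|a(t)\|_1\lesssim G|M|.\tag{17}$$

The field $(e^{i\eta\cdot x}-1)a$ solves the same linear equation, with a commutator source. By (4), this source has $H^{-1}$ norm at most $C\sigma|\eta|\|a\|_0$. So (12) bounds the field in $L^2$ by $\lesssim|\eta|K^{5/2}G_t|M|$. Summing over $\eta$, we find that every $f$ with spectrum in $|\eta|\le2/\Lambda$ satisfies
$$\|(f-f(0))a(t)\|_0\lesssim\Lambda^{-1}K^{5/2}G_t|M|\,\|f\|_{\mathcal A}.\tag{18}$$

Define the stress
$$R_N(M,\phi)=\int_0^T\!\!\int_{\mathbb T_N}\big(a\otimes a+\partial_2U_1\,a_2\,a_h\odot e_1\big)\,dx\,dt,$$
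and let $R_N^\circ$ be its traceless part. It is continuous in $(M,\phi)$ and quadratic in $M$.

**Lemma 9.** There is $\Theta=\Theta(\sigma)\ge1$ with $\Theta\lesssim1$ such that, for all $N,T,M$,
$$\Theta^{-1}G^2|M|^2\le\max_\phi|R_N^\circ(M,\phi)|\le\Theta G^2|M|^2.$$

*Proof.* The upper bound follows from (17). For the lower bound, note that the $22$ and $33$ entries of $a_h\odot e_1$ vanish. Hence
$$(R_N)_{22}-(R_N)_{33}=\|a_2\|_{L^2L^2}^2-\|a_3\|_{L^2L^2}^2.$$

For any ball $\mathcal B$, the form $M\mapsto\int_{\mathcal B}|e_2\cdot\mathbb P(\xi)M\xi|^2d\xi$ is positive definite. Indeed, if it vanishes, then $|\xi|^2(M\xi)_2=\xi_2(\xi\cdot M\xi)$ identically. Then $|\xi|^2$ divides $\xi\cdot M\xi$, so $M$ is scalar and hence zero.

The corresponding Riemann sums converge as $N\to\infty$. Thus Proposition 5(c) gives a phase with $\|a_2\|_{L^2L^2}\gtrsim G|M|$. By Proposition 5(b),
$$\|a_3\|_{L^2L^2}\le\tfrac12\|a_2\|_{L^2L^2}+CG^{1-\gamma}K^{9/2}|M|.$$
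The last term is at most $G^{1-\gamma/2}|M|$, and the lower bound follows. ∎

Put $\delta_0=K^{-2/3}$ and $\delta_1=K^{-1}$. A divergence-free field $w$ is *in state $\iota\in\{0,1\}$ for $M$* if
$$\|w\|_1\le\rho^4m,\qquad\|w-\iota h(M)\|_{-6}\le\delta_\iota m.$$
Let $\mathcal Rf(x)=\rho f(\rho x)$. This maps fields on $\mathbb T_N$ to fields on $\mathbb T_{N/\rho}$, with
$$\|\mathcal Rf\|_0=\rho^{-1/2}\|f\|_0,\qquad\|\mathcal Rf\|_1\le\rho^{1/2}\|f\|_1.$$

**Proposition 10.** The following holds for all sufficiently large $\sigma$. Let $N\ge\rho^2$ be a multiple of $\rho$, let $A=Y+W$ be as in Lemma 6, and let
$$|M|\le\Theta m,\qquad M'=\rho^{-3}R_N^\circ(M,\phi),\qquad0\le s\le T/\rho^2.$$
Suppose that $\|z\|_{L^{10}(0,T;H^1)}\le G^{-3}$ and that $v(s)-A(s)$ is in state $\iota$ for $M$. Then (1) has a solution $v\in C([s,T];H^1)$, and
$$h(M')+\mathcal R(v(T)-Y(T))$$
is in state $1-\iota$ for $M'$ on $\mathbb T_{N/\rho}$.

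*Proof.* **Step 1: existence.** The field $w=v-A$ solves
$$\partial_tw-\Delta w+2B(A,w)=-B(w,w)-F,\qquad F=\operatorname{Res}A+2B(A+w,z)+B(z,z).$$
Since $t^{-3/4}\in L^{5/4}(0,T)$, the bounds (3) give local existence in $H^1$, and continuation while $\|w\|_1$ stays bounded.

While $\|w\|_1\le1$, we have $\|F\|_{L^5H^{-1/2}}\lesssim m/\Lambda$. By (12), the running supremum $X$ of $\|w(t)\|_1/G_t$ then satisfies
$$X\lesssim\rho^4m+GX^2.$$
The quantity $G\rho^4m=\rho^7/G$ is exponentially small in $\sigma$. A continuity argument gives existence on $[s,T]$, with $X\lesssim\rho^4m$. Consequently
$$\|w(t)-S_A(t,s)w(s)\|_1\lesssim G(m/\Lambda+G\rho^8m^2)\lesssim Gm/\Lambda.\tag{19}$$

**Step 2: comparison with $a$.** We have
$$S_A(t,s)h-a(t)=S_A(t,s)(h-a(s))-2\int_s^tS_A(t,t')B(A-U,a)\,dt'.$$
By (5) and the equation for $a$, $\|h-a(s)\|_0\lesssim\rho^{-2}K^{9/2}m$. By Lemma 6, (17), and (18) with $f=\chi$,
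$$\|B(A-U,a)(t')\|_{-1}\lesssim K^{-5/2}G_{t'}m.$$
So (12) gives $\|S_A(t,s)h-a(t)\|_0\lesssim K^{-5/2}Gm$. Together with (15) and (19), this yields
$$\|w\|_1\lesssim Gm,\qquad\|w-\iota a\|_0\lesssim\delta_\iota Gm.$$
Put $\delta'=\delta_1$ if $\iota=1$, and $\delta'=\delta_0^2$ if $\iota=0$. In both cases $\delta'=K^{-1/3}\delta_{1-\iota}$. Since $G^2m^2=\rho^3m$,
$$\|w\otimes w-\iota\,a\otimes a\|_{L^1}\lesssim\delta'\rho^3m.\tag{20}$$

**Step 3: size at time $T$.** Write $v(T)-Y(T)=b+q$, where
$$b=W(T)+S_A(T,s)w(s)-\int_s^TS_A(T,t)F\,dt,\qquad q=-\int_s^TS_A(T,t)B(w,w)\,dt.$$
Since $\|w(s)\|_{-6}\lesssim m$, estimate (13) gives $\|b\|_1\lesssim m$ and $\|q\|_1\lesssim\rho^3m$. Also $|M'|\lesssim m$ by Lemma 9. Hence
$$\|h(M')+\mathcal R(b+q)\|_1\lesssim\rho^{7/2}m.$$
This gives the first state condition for large $\sigma$. Moreover $\|\mathcal Rb\|_0\lesssim\rho^{-1/2}m$.

**Step 4: identification of $\mathcal Rq$.** Let $\varphi$ be real and divergence-free on $\mathbb T_{N/\rho}$, with $\|\varphi\|_6\le1$. Let $\varphi'$ be its part with frequencies $|\xi|\le\Lambda$. Then
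$$|\langle\mathcal Rq,\varphi-\varphi'\rangle|\lesssim\rho^{5/2}m\Lambda^{-6}=m/\Lambda.$$
The field $\psi_T=\rho\varphi'(\cdot/\rho)$ satisfies the hypotheses of Lemma 8. By duality,
$$\langle\mathcal Rq,\varphi'\rangle=\rho^{-3}\langle q,\psi_T\rangle=\rho^{-3}\int_s^T\!\!\int w\otimes w:\nabla\psi.$$
We make four replacements in the last expression.

1. Since $\|\nabla\psi\|_{L^\infty}\lesssim1$, estimate (20) lets us replace $w\otimes w$ by $\iota\,a\otimes a$. The error is $\lesssim\delta'm$.
2. By Lemma 8, we replace $a\otimes a:\nabla\psi$ by $\Sigma:(a\otimes a+\chi\,\partial_2U_1\,a_2\,a_h\odot e_1)$. The error is $\lesssim\Lambda^{-1/2}m$, since derivatives of $\chi\Sigma$ gain $\Lambda^{-1}$.
3. By (18), we replace both $\Sigma$ and $\chi\Sigma$ by $\Sigma(0)=\operatorname{def}\varphi'(0)$. The error is $\lesssim\Lambda^{-1}K^{5/2}m$.
4. We extend the time integral to $[0,T]$. The error is $\lesssim\rho^{-2}m$.

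Since $\Sigma(0)$ is traceless, the result is $\iota M':\nabla\varphi'(0)$. By (3), this differs from $-\iota\langle h(M'),\varphi\rangle$ by at most $CK^{-3}|M'|$, because only frequencies above $K$ contribute to the difference.

All these errors are $\lesssim\delta'm$. Therefore
$$\|\mathcal R(v(T)-Y(T))+\iota h(M')\|_{-6}\lesssim K^{-1/3}\delta_{1-\iota}m.$$
This gives the second state condition for large $\sigma$. ∎

## 6. Proof of Theorem 3

Fix $\sigma$ large enough for Proposition 10 and for the estimates below. In (i) and (ii), constants may depend on this $\sigma$.

Every sufficiently small $t_1$ can be written as $T/(\rho N_1)^2$, with $T\in[\sigma^2,2\sigma^2]$ and a large integer $N_1$. Put $N_k=\rho^{k-1}N_1$, so that $t_k=T/N_{k+1}^2$. For a field $f$ on the original torus, put
$$f^{(k)}(t,x)=N_k^{-1}f(t/N_k^2,x/N_k),\qquad x\in\mathbb T_{N_k}.$$
This scaling preserves (1).

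**The matrices.** We claim that there are $M_k$ and $\phi_k$, $k\ge1$, with
$$\Theta^{-1}m\le|M_k|\le\Theta m,\qquad M_{k-1}=\rho^{-3}R_{N_k}^\circ(M_k,\phi_k)\quad(k\ge2).$$
For a finite chain, start from any $M_n\ne0$ and choose the maximizing phases of Lemma 9 successively. Then
$$|M_{k-1}|/m=\theta_k(|M_k|/m)^2,\qquad\theta_k\in[\Theta^{-1},\Theta].$$
Multiplying $M_n$ by a positive scalar does not change the numbers $\theta_k$, so we can arrange $|M_1|=m$. Induction upward in $k$ gives the required bounds. Compactness and a diagonal argument then give the infinite chain. Put $h_k=h(M_k)$ on $\mathbb T_{N_k}$.

**The data.** Let $Y_1=y_0^{(1)}$, constant in time. Its frequencies and its $\mathcal A$ norm are at most $C(y_0)/N_1$, and its residual has $L^2$ norm at most $C(y_0)N_1^{-3/2}$. So it is a background when $t_1$ is small.

Given a background $Y_k$, let $A_k=Y_k+W_k$ be given by Lemma 6 with phase $\phi_k$. Set
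$$Y_{k+1}(t,x)=\rho^{-1}(A_k+h_k)(t/\rho^2,x/\rho).$$
The field $A_k+h_k$ has spectrum in $|\xi|\le2K$ and $\mathcal A$ norm $\lesssim1$. Its residual is
$$\operatorname{Res}A_k-\Delta h_k+2B(A_k,h_k)+B(h_k,h_k),$$
which has $L^2$ norm $\lesssim K^{9/2}m$. The rescaling multiplies these three bounds by $\rho^{-1}$, $\rho^{-1}$ and $\rho^{-3/2}$ respectively. So $Y_{k+1}$ is a background.

Define $y_n$ by $y_n^{(n)}=A_n(0)+h_n$. Then
$$y_n-y_{n-1}=N_n(W_n(0)+h_n)(N_n\,\cdot).$$
This field has degree at most $2KN_n$ and $L^2$ norm at most $2\Lambda^2N_n^{-1/2}$, which proves (i).

**The noise.** By (2), $E\|z^{(j)}(t)\|_1^2\le(T+1)\operatorname{tr}Q/N_j$ for $t\le T$. Let $\Omega_k$ be the event
$$\|z^{(j)}\|_{L^{10}(0,T;H^1)}+\|z^{(j)}(T/\rho^2)\|_0\le G^{-3}\quad\text{for all }j\ge k.$$
Gaussian moment bounds and Chebyshev's inequality give
$$P[\Omega_k^c]\le C\operatorname{tr}Q\sum_{j\ge k}N_j^{-1}\le C\sqrt{t_k}\operatorname{tr}Q.$$

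**The evolution.** Work on $\Omega_k$, and solve (1) from $y_n$, where $n>k$. Initially $v^{(n)}(0)-A_n(0)=h_n$ is in state $1$ for $M_n$. Apply Proposition 10 at scale $n$ with $s=0$, and then at scales $n-1,\dots,k+1$ with $s=T/\rho^2$. Consecutive applications match, because
$$v^{(j-1)}(T/\rho^2)-A_{j-1}(T/\rho^2)=h_{j-1}+\mathcal R\big(v^{(j)}(T)-Y_j(T)\big).$$

We obtain $v\in C([0,t_k];V_1)$ such that $(v^{(k)}-A_k)(T/\rho^2)$ is in state $\iota=\mathbf 1_{\{n-k\text{ even}\}}$ for $M_k$. By Lemma 4, under any $P\in\mathcal C(y_n)$, we have $u=v+z$ on $[0,t_k]$ almost surely on $\Omega_k$.

Finally, define
$$\ell_k(y)=\frac{\langle y^{(k)}-A_k(T/\rho^2),\,h_k\rangle_{H^{-6}}}{\|h_k\|_{-6}^2}.$$
This functional depends on finitely many Fourier coefficients. We have $\|h_k\|_{-6}\ge cm/\Theta$ with an absolute constant $c>0$. So on $\Omega_k$,
$$|\ell_k(u(t_k))-\iota|\le c^{-1}\Theta\big(K^{-2/3}+G^{-3}/m\big)\le\tfrac14.$$
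This proves (ii). ∎

## References

1. S. Albeverio, A. Debussche, L. Xu, *Exponential mixing of the 3D stochastic Navier–Stokes equations driven by mildly degenerate noises*, Appl. Math. Optim. 66 (2012).
2. D. Albritton, E. Brué, M. Colombo, *Non-uniqueness of Leray solutions of the forced Navier–Stokes equations*, Ann. of Math. 196 (2022).
3. E. Brué, R. Jin, Y. Li, D. Zhang, *Non-uniqueness in law of Leray solutions to 3D forced stochastic Navier–Stokes equations*, arXiv:2309.09753.
4. M. Cadiot, A. D. Ionescu, H. Jia, S. Palasek, *On the non-uniqueness of solutions of the axi-symmetric swirl-free Navier–Stokes equations, II*, arXiv:2611.27984.
5. M. Coiculescu, S. Palasek, *Non-uniqueness of smooth solutions of the Navier–Stokes equations from critical data* (2025).
6. G. Da Prato, A. Debussche, *Ergodicity for the 3D stochastic Navier–Stokes equations*, J. Math. Pures Appl. 82 (2003).
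7. F. Flandoli, M. Romito, *Markov selections for the 3D stochastic Navier–Stokes equations*, Probab. Theory Related Fields 140 (2008).
8. Y. Giga, *Solutions for semilinear parabolic equations in $L^p$ and regularity of weak solutions of the Navier–Stokes system*, J. Differential Equations 62 (1986).
9. M. Hofmanová, R. Zhu, X. Zhu, *Non-uniqueness in law of stochastic 3D Navier–Stokes equations*, arXiv:1912.11841.
10. M. Hofmanová, R. Zhu, X. Zhu, *Non-uniqueness of Leray–Hopf solutions for stochastic forced Navier–Stokes equations*, arXiv:2309.03668.
11. T. Y. Hou, X. Qin, P. Song, W. Zhang, *A viscous cascade construction of nonunique Leray–Hopf solutions to the unforced 3D Navier–Stokes equations*, arXiv:2611.06117.
12. T. Y. Hou, Y. Wang, C. Yang, *Nonuniqueness of Leray–Hopf solutions to the unforced incompressible 3D Navier–Stokes equation*, arXiv:2509.25116.
13. L. D. Meshalkin, Ya. G. Sinai, *Investigation of the stability of a stationary solution of a system of equations for the plane movement of an incompressible viscous liquid*, J. Appl. Math. Mech. 25 (1961).
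14. S. Palasek, *Non-uniqueness in the Leray–Hopf class for a dyadic Navier–Stokes model* (2024).
15. M. Romito, *Critical strong Feller regularity for Markov solutions to the Navier–Stokes equations*, arXiv:1003.4623.
16. M. Romito, *An almost sure energy inequality for Markov solutions to the 3D Navier–Stokes equations*, arXiv:0902.1407.
17. M. Romito, L. Xu, *Ergodicity of the 3D stochastic Navier–Stokes equations driven by mildly degenerate noise*, Stochastic Process. Appl. 121 (2011).
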